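\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bL}{\mathbf L}
\newcommand{\bH}{\mathbf H}
\newcommand{\oL}{\overline L}
\newcommand{\oH}{\overline H}
\newcommand{\oh}{\overline h}
\newcommand{\x}{\mathbf x}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{\textsc{Nearly Linear Convergence Rate and Exact Correctors for Quasi-Periodic Hamilton--Jacobi Equations at Almost Every Velocity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

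\begin{document}

\begin{abstract}
We study convex Hamilton--Jacobi equations on $\R^d$ that are quasi-periodic with $N$ frequencies, with no smallness assumption. For typical frequencies and $N\le 2d$, we prove that at almost every velocity the homogenization error is $\mathcal O(\ep|\log\ep|^\beta)$, which is the periodic rate up to a logarithm. In the plane we prove a weak KAM theorem: at almost every velocity above the minimal energy, the cell problem has a H\"older continuous quasi-periodic solution, unique up to a constant. An analytic example shows that in dimension three bounded correctors may not exist and a power of the logarithm is needed. For $N>2d$ we show that the optimal exponent at almost every velocity is $2d/(N-1)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $N>d\ge1$, let $A$ be a real $N\times d$ matrix, and let $\bH:\T^N\times\R^d\to\R$ be convex and coercive in its second variable. For a phase $\theta\in\T^N=\R^N/\Z^N$ and $g\in\mathrm{Lip}(\R^d)$, consider the viscosity solution of
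\begin{equation}\tag{$C_\ep$}
u^\ep_t+\bH\Big(\theta+\frac{Ax}{\ep},Du^\ep\Big)=0\quad\text{in }\R^d\times(0,\infty),\qquad u^\ep(\cdot,0)=g.
\end{equation}
If $A\R^d$ is dense in $\T^N$, Ishii's theorem \cite{Ishii} provides an effective Hamiltonian $\oH$, independent of $\theta$, such that $u^\ep$ tends to the solution of
\begin{equation}\tag{C}
u_t+\oH(Du)=0\quad\text{in }\R^d\times(0,\infty),\qquad u(\cdot,0)=g.
\end{equation}

Two facts are central to the periodic theory. The error $u^\ep-u$ is $\mathcal O(\ep)$, and the cell problem
\begin{equation}\tag{CP}\label{CP}
\bH(\theta+Ax,p+Dw)=\oH(p)\quad\text{in }\R^d
\end{equation}
has a periodic solution, called a corrector or a weak KAM solution. Both can fail in quasi-periodic media: in the one-dimensional example of Lions and Souganidis \cite{LS}, \eqref{CP} has no sublinear solution. That example concerns a single velocity, namely zero. We ask what happens at a \emph{typical} velocity. It turns out that much of the periodic theory survives, in every dimension, as long as $N\le2d$.

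\subsection{Literature and Contributions}
Periodic correctors were constructed in \cite{LPV}. The rate $\mathcal O(\ep^{1/3})$ of \cite{CDI} was improved, for convex Hamiltonians, to $\mathcal O(\ep)$. This was done in several cases in \cite{MTY}, and in general by Tran and Yu \cite{TY}, who used the curve cutting argument of Burago \cite{Bu}. Improved rates at almost every point appear in \cite{LTY}, for periodic viscous equations.

For almost periodic media, Armstrong, Cardaliaguet and Souganidis \cite{ACS} adapted the method of \cite{CDI} and bounded the error by a modulus of almost periodicity. Hu, Tu and Zhang \cite{HTZ} found explicit polynomial rates for mechanical Hamiltonians with $d=1$, and Tu, Zhang and Zhu \cite{TZZ} sharpened them. These two papers use the explicit one-dimensional corrector, and their upper bounds need $\oH\in\mathrm C^1$.

When $d\ge2$ there is no formula for correctors. Metric criteria for their existence in stationary ergodic media are studied in \cite{DS}. Cardaliaguet and Souganidis \cite{CS} obtain almost surely sublinear correctors, without a growth rate, at extreme points of the sublevel sets of $\oH$. For the related Frenkel--Kontorova models, see \cite{GPT1,GPT2} on calibrated configurations and weak KAM solutions, and \cite{SL} on KAM theory. We know of no published result giving bounded correctors, or a rate close to $\mathcal O(\ep)$, for general spatially quasi-periodic Hamiltonians with $d\ge2$ outside perturbative regimes.

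Our first contribution is an induction on scales built on the cutting argument of \cite{Bu,TY}. An optimally placed curve of duration $t$ tolerates a phase error $t^{-1/2}$. At a typical velocity, a box of length $t$ and width $t^{1/2}$ can be reached at bounded effective cost. Such a box contains every phase to this precision if $t^{(d+1)/2}\gg t^{(N-d)/2}$, that is, if $N<2d+1$. Pieces of minimizers can then be joined by minimizers of duration $t^b$ with $b<1$, and only about $\log\log t$ scales occur.

Our second contribution is a rigidity estimate in the plane: any two good approximate correctors differ by almost a constant. As in the periodic Aubry--Mather theory \cite{Ba}, the reason is that planar curves must cross. No regularity of $\oH$ is assumed in either argument.

\subsection{Setting and main results}
We assume that $\bH(\theta,\cdot)$ is the Legendre transform of $\bL(\theta,\cdot)$, and that for some $\Lambda,c_A,\sigma>0$ the following hold.
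\begin{itemize}
\item[$(\mathcal A_1)$] $\bL\in \mathrm C(\T^N\times\R^d)$ is convex in $\xi$, and $\Lambda^{-1}|\xi|^2-\Lambda\le\bL(\theta,\xi)\le\Lambda(1+|\xi|^2)$.
\item[$(\mathcal A_2)$] $\bL(\theta+\zeta,\xi)+\bL(\theta-\zeta,\xi)-2\bL(\theta,\xi)\le\Lambda(1+|\xi|^2)|\zeta|^2$ for all $\zeta\in\R^N$.
\item[$(\mathcal D_\sigma)$] $|A^{\mathsf T}k|\ge c_A|k|^{-\sigma}$ for all $k\in\Z^N\setminus\{0\}$.
\end{itemize}
Mechanical, magnetic and Riemannian Lagrangians with $\mathrm C^{1,1}$ coefficients satisfy $(\mathcal A_1)$ and $(\mathcal A_2)$. Let $\oL$ be the Legendre transform of $\oH$, and define the minimal action
\[
m(\theta;t,x)=\inf\Big\{\int_0^t\bL(\theta+A\gamma,\dot\gamma)\,ds:\ \gamma\in\mathrm{AC}([0,t];\R^d),\ \gamma(0)=0,\ \gamma(t)=x\Big\}.
\]
A segment $s\mapsto x_0+sv$, $0\le s\le t_1$, is a \emph{characteristic of $u$} if $u(x_0+t_1v,t_1)=g(x_0)+t_1\oL(v)$. The set $\mathcal G\subset\R^d$ of \emph{typical velocities} is given in Definition \ref{def:G}. It has full Lebesgue measure and does not depend on $\theta$ or $g$.

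\begin{theorem}\label{thm:rate}
Assume $(\mathcal A_1)$, $(\mathcal A_2)$ and $(\mathcal D_\sigma)$ with $\sigma<1+1/d$. There is $\beta=\beta(d,\sigma)>0$ such that the following hold for every $v\in\mathcal G$ and $p=D\oL(v)$.
\begin{itemize}
\item[(i)] There is $C$ such that $|m(\theta;t,tv)-t\oL(v)|\le C(\log t)^\beta$ for all $\theta\in\T^N$ and $t\ge2$.
\item[(ii)] Let $g\in\mathrm{Lip}(\R^d)$ and let $s\mapsto x_0+sv$, $0\le s\le t_1$, be a characteristic of $u$. For $0<t<t_1$ and $x=x_0+tv$, there is $C$ such that for all $\theta$ and all small $\ep$,
\[
|u^\ep(x,t)-u(x,t)|\le C\ep|\log\ep|^\beta .
\]
\item[(iii)] For almost every $\theta$, \eqref{CP} has a viscosity solution with $|w(x)|\le C_\theta\log^{\beta+2}(2+|x|)$.
\end{itemize}
\end{theorem}

For $0<\delta\le1$, let $W_\delta:\T^N\to\R$ be the function for which $w(x)=W_\delta(\theta+Ax)$ is the bounded viscosity solution of
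\begin{equation}\label{eq:disc}
\delta w+\bH(\theta+Ax,p+Dw)=\oH(p)\quad\text{in }\R^d.
\end{equation}

\begin{theorem}[Weak KAM theorem in the plane]\label{thm:plane}
Let $d=2$, and assume $(\mathcal A_1)$, $(\mathcal A_2)$ and $(\mathcal D_\sigma)$ with $\sigma<3/2$. Let $v\in\mathcal G$ and $p=D\oL(v)$, and suppose that $\oH(p)>\min\oH$. Then there is $W\in\mathrm C(\T^N)$, unique up to an additive constant, such that $x\mapsto W(\theta+Ax)$ is a viscosity solution of \eqref{CP} for every $\theta$. It is H\"older continuous, and for some $\kappa=\kappa(\sigma)>0$,
\[
\osc_{\T^N}(W_\delta-W)\le C\delta^\kappa .
\]
In particular $|u^\ep-u|\le C\ep$ on $\R^2\times[0,\infty)$ when $g(x)=p\cdot x$.
\end{theorem}

\begin{remark}\label{rem:intro}\quad
\begin{itemize}
\item[(i)] By the Borel--Cantelli lemma, almost every $A$ satisfies $(\mathcal D_\sigma)$ for all $\sigma>(N-d)/d$. So both theorems apply to almost every $A$ when $N\le2d$. They also apply to the frequencies of planar quasicrystals with $5$-, $8$- or $12$-fold symmetry ($N=4$), and Theorem \ref{thm:rate} applies to icosahedral ones ($d=3$, $N=6$). In these cases $\sigma=1$, because a nonzero algebraic integer has norm of modulus at least $1$.
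\item[(ii)] For $d=1$, Theorem \ref{thm:rate} covers the prototypes of \cite{HTZ} with exponent $\gamma\ge1$ and Diophantine index below $2$. This includes almost all of the small velocities that obstruct the upper bound there. In contrast to \cite{HTZ,TZZ}, our constants depend on $v$.
\item[(iii)] Let $\bH=\frac12|p|^2-\mathbf U$ with $\mathbf U\in\mathrm C^{1,1}$, $\min\mathbf U=0$ and $d=2$. For $c>0$ we may apply Theorem \ref{thm:plane} to the homogeneous Hamiltonian $|p|^2/(2(c+\mathbf U))$. This gives a quasi-periodic corrector on \emph{every} level curve $\{\oH=c\}$, for almost every normal direction.
\item[(iv)] Fix $M$ and let $g(x)=K|x|$ with $K$ large. Moving the starting point of a minimizer by $x'$ costs at most $C|x'|$, so $u^\ep(x,t)=\ep m(\theta;t/\ep,x/\ep)$ for $|x|\le Mt$. The rate $\ep|\log\ep|^\beta$ therefore holds almost everywhere in this cone. For the same reason, the lower bounds on $m$ below are lower bounds on $u^\ep-u$.
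\end{itemize}
\end{remark}

\subsection{Optimality}
The logarithm in Theorem \ref{thm:rate} and the restriction to the plane in Theorem \ref{thm:plane} are both necessary.

\begin{theorem}\label{thm:3d}
For $d=3$ and $N=6$, there are a matrix $A$ satisfying $(\mathcal D_1)$, a real analytic Hamiltonian $\bH=\frac12|p|^2+\mathbf X(\theta)\cdot p-\mathbf V(\theta)$, and a nonempty open set of velocities $v$ with the following properties. We have $D\oL(v)=0$ and $\oH(0)>\min\oH$. For $p=0$, \eqref{CP} has no bounded solution for any $\theta$. Finally, for all $\theta$ and all large $t$,
\[
m(\theta;t,tv)-t\oL(v)\ge c\,\frac{\log t}{\log\log t}.
\]
\end{theorem}

With more frequencies the rate is a power, which we determine.

\begin{theorem}\label{thm:many}\quad
\begin{itemize}
\item[(i)] Assume $(\mathcal A_1)$, $(\mathcal A_2)$ and $(\mathcal D_\sigma)$ with $\sigma\ge1+1/d$. For every $0<\mu<2d/(\sigma d+d-1)$, parts (i) and (ii) of Theorem \ref{thm:rate} hold with the bounds $Ct^{1-\mu}$ and $C\ep^\mu$. Thus if $N\ge2d+1$, then for almost every $A$ they hold for every $\mu<2d/(N-1)$.
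\item[(ii)] Let $N\ge2d+2$ and let $A\R^d$ be dense in $\T^N$. There are $c>0$ and a Lagrangian satisfying $(\mathcal A_1)$ and $(\mathcal A_2)$, smooth in $\theta$, such that for $0<|v|<1/2$ and every large $t$,
\[
m(\theta;t,tv)-t\oL(v)\ge c\,t^{1-\frac{2d}{N-1}}
\]
on a set of phases $\theta$ of measure at least $1/2$.
\end{itemize}
\end{theorem}

\subsection{Organization of the paper}
Section \ref{sec:prelim} defines the typical velocities and proves two properties of the action. Theorem \ref{thm:rate} and Theorem \ref{thm:many}(i) are proved together in Section \ref{sec:rate}, and Theorem \ref{thm:plane} in Section \ref{sec:plane}. Section \ref{sec:ex} contains the examples and two open questions.

\section{Typical velocities and the minimal action}\label{sec:prelim}

\subsection{Notations and definitions}
We use the following standard facts \cite{Ishii,Tran}. For every $p$, $\theta$ and $\tau>0$, there is a bounded Lipschitz function that satisfies \eqref{CP} up to an error $\tau$ in the viscosity sense. For every $\theta$, homogenization takes the variational form
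\begin{equation}\label{eq:hom}
\ep\,m(\theta;t/\ep,x/\ep)\longrightarrow t\oL(x/t)\quad\text{locally uniformly in }(0,\infty)\times\R^d.
\end{equation}
In particular $\oL$ obeys the bounds in $(\mathcal A_1)$. We also use the optimal control formulas for $(C_\ep)$ and \eqref{eq:disc}, and the Hopf--Lax formula for (C). A set is $\eta$-dense in $\T^N$ if every point of $\T^N$ is within distance $\eta$ of it.

\begin{definition}\label{def:G}
A vector $v\ne0$ belongs to $\mathcal G$ if the following two conditions hold.
\begin{itemize}
\item[$(\mathcal G_1)$] There are $p\in\R^d$ and $\Gamma>0$ with $0\le\oL(v+\xi)-\oL(v)-p\cdot\xi\le\Gamma|\xi|^2$ for all $\xi\in\R^d$.
\item[$(\mathcal G_2)$] If $a,b,r>0$ and $\sigma da<b+(d-1)r$, then for all large $T$ the set $\{A(sv+y):|s|\le T^b,\ |y|\le T^r\}$ is $T^{-a}$-dense in $\T^N$.
\end{itemize}
\end{definition}

\begin{lemma}
Under $(\mathcal A_1)$ and $(\mathcal D_\sigma)$, the set $\mathcal G$ has full measure.
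\end{lemma}

\begin{proof}
Condition $(\mathcal G_1)$ holds almost everywhere, by Alexandrov's theorem and the quadratic growth of $\oL$. For $(\mathcal G_2)$ it suffices to treat each rational triple $(a,b,r)$.

We use Khinchin's flatness theorem (see \cite{KL}): there is $C_N$ such that a symmetric convex body $\mathcal B\subset\R^N$ with $\max_{\zeta\in\mathcal B}k\cdot\zeta\ge C_N$ for all $k\in\Z^N\setminus\{0\}$ satisfies $\mathcal B+\Z^N=\R^N$. Take for $\mathcal B$ the closed $T^{-a}$-neighborhood in $\R^N$ of the set in $(\mathcal G_2)$. If density fails for some $T\in[R,2R]$, where $R=2^j$, then some $k\ne0$ satisfies
\[
|k|\le CR^a,\qquad|A^{\mathsf T}k|\le CR^{-r},\qquad|A^{\mathsf T}k\cdot v|\le CR^{-b}.
\]
By $(\mathcal D_\sigma)$, the vectors $A^{\mathsf T}k$ with $|k|\le CR^a$, including $0$, are $cR^{-a\sigma}$-separated. So for dyadic $\rho\in[cR^{-a\sigma},CR^{-r}]$, at most $C(\rho R^{a\sigma})^d$ of them have length in $(\rho/2,\rho]$. Each of these excludes a subset of $\{|v|\le M\}$ of measure at most $C_MR^{-b}/\rho$. The excluded measure is therefore at most
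\[
C_MR^{\sigma da-b}\sum_\rho\rho^{d-1}\le C_M\,j\,R^{\sigma da-b-(d-1)r}.
\]
This is summable in $j$, and the Borel--Cantelli lemma concludes.
\end{proof}

\subsection{The reduced action}
Until the end of Section \ref{sec:plane} we fix $v\in\mathcal G$ and $p=D\oL(v)$. The constants $c,C>0$ may depend on $v$, $A$ and $\bL$, but not on the phase. Put
\[
\bL_p(\theta,\xi)=\bL(\theta,\xi)-p\cdot\xi+\oH(p).
\]
The \emph{cost} of a curve $\gamma$ in the phase $\theta$ is $\int\bL_p(\theta+A\gamma,\dot\gamma)\,ds$. A curve has \emph{type} $z=(t,y)\in(0,\infty)\times\R^d$ if its duration is $t$ and its displacement is $\pi(z)=tv+y$. Since $\oH(p)=p\cdot v-\oL(v)$, the least cost of a curve of type $z$ starting at $0$, and its homogenized counterpart, are
\[
h(\theta;z)=m(\theta;t,tv+y)-t\oL(v)-p\cdot y,\qquad
\oh(z)=t\oL(v+y/t)-t\oL(v)-p\cdot y.
\]
Write $h_-(z)=\inf_\theta h(\theta;z)$, $h_+(z)=\sup_\theta h(\theta;z)$ and $\langle z\rangle=t+|y|^2/t$. By Jensen's inequality, comparison with a straight line, and $(\mathcal G_1)$,
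\begin{equation}\label{eq:basic}
c\langle z\rangle-Ct\le h(\theta;z)\le C_1\langle z\rangle,\qquad0\le\oh(z)\le\Gamma|y|^2/t.
\end{equation}
Concatenating curves gives
\begin{equation}\label{eq:sub}
h(\theta;z+z')\le h(\theta;z)+h(\theta+A\pi(z);z').
\end{equation}

\begin{lemma}[Change of phase]\label{lem:phase}
For every $z$ there is $\theta_z\in\T^N$ such that for all $\theta$,
\[
h(\theta;z)\le h_-(z)+C\langle z\rangle\dist(\theta,\theta_z)^2.
\]
\end{lemma}

\begin{proof}
By $(\mathcal A_1)$ and \eqref{eq:basic}, the infimum defining $h(\theta;z)$ may be restricted to the curves with $\int(1+|\dot\gamma|^2)\le C\langle z\rangle$, a class that does not depend on $\theta$. By $(\mathcal A_2)$, the function $h(\theta;z)-C\langle z\rangle|\theta|^2$ is then an infimum of concave functions on $\R^N$. So $h(\cdot;z)$ is continuous and has a minimum point $\theta_z$. Moreover
\[
h(\theta_z+\zeta;z)\le2h(\theta_z;z)-h(\theta_z-\zeta;z)+C\langle z\rangle|\zeta|^2\le h_-(z)+C\langle z\rangle|\zeta|^2.\qedhere
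\]
\end{proof}

The next lemma is a form of the cutting argument of \cite{Bu,TY}. The idea of halving repeatedly without increasing the number of pieces is due to Stromquist and Woodall \cite{SW}. Set $n=d+2$.

\begin{lemma}[Cutting]\label{lem:cut}
Every $z=(t,y)$ with $t\ge1$ is a sum of types $z_1,\dots,z_k$ with $k\le n$ and
\[
\sum_ih_-(z_i)\le\oh(z)+1,\qquad\sum_i\langle z_i\rangle\le C\langle z\rangle.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hom}, for large $j$ there is a curve $\gamma$ of type $2^jz$ whose cost in the phase $0$ is at most $2^j(\oh(z)+1)$. Let $F=(1,\dot\gamma-v,\bL_p(A\gamma,\dot\gamma))$, an integrable function with values in $\R^n$.

The Hobby--Rice theorem \cite{HR} states that, for an integrable $\R^n$-valued function on an interval, one can make at most $n$ cuts and divide the pieces into two families with equal integrals. Apply it to a union of at most $n$ intervals placed end to end. There are at most $2n$ pieces, so one of the two families has at most $n$. After $j$ such steps we have at most $n$ intervals on whose union the integral of $F$ is $2^{-j}\int F$. Let $z_i$ be the types of the corresponding parts of $\gamma$. Then $\sum z_i=z$ and the first inequality holds. The second follows from the first and \eqref{eq:basic}.
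\end{proof}

\section{Rate of convergence for homogenization}\label{sec:rate}

Fix $\chi\in[0,1)$ with
\begin{equation}\label{eq:chi}
(1-\chi)(\sigma d+d-1)<2d.
\end{equation}
The value $\chi=0$ is allowed exactly when $\sigma<1+1/d$. Put $a=(1-\chi)/2$ and $r=(b+\chi)/2$. For $b=1$, the inequality $\sigma da<b+(d-1)r$ is the same as \eqref{eq:chi}, so we can fix $b\in(0,1)$ for which it holds. Note that
\[
T^{1-2a}=T^{2r-b}=T^\chi .
\]
Fix also $b'\in(b,1)$, and define
\[
\beta=\frac{\log(n+1)}{\log(1/b')},\qquad\Phi(t)=(1+t)^\chi\log^\beta(2+t).
\]

\subsection{Gluing at a smaller scale}
Let $\Gamma_1=\max\{2\Gamma+1,C_1\}$ and
\[
E(T)=\sup\big\{h_+(t,y)-\Gamma_1|y|^2/t:\ 0<t\le T,\ y\in\R^d\big\}.
\]
The function $E$ is nondecreasing, and $0\le E(T)\le C_1T$ by \eqref{eq:basic}. Define
\begin{gather*}
Q_T=\{(s,y):T^b\le s\le3T^b,\ |y|\le T^r\},\qquad \hat q_T=((3n+1)T^b,0),\\
G(T)=E((3n+1)T^b)+\Gamma_1n^2T^\chi .
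\end{gather*}
By $(\mathcal G_2)$ there is $T_0$ such that $A\pi(Q_T)$ is $T^{-a}$-dense in $\T^N$ for $T\ge T_0$.

\begin{lemma}[Gluing]\label{lem:glue}
Let $T\ge T_0$.
\begin{itemize}
\item[(i)] For any types $z_1,\dots,z_k$ with $k\le n$,
\[
h_+\Big(\hat q_T+\sum_iz_i\Big)\le\sum_i\big(h_-(z_i)+CT^{-2a}\langle z_i\rangle\big)+(n+1)G(T).
\]
\item[(ii)] For every type $z$ there is $q\in Q_T$ with $\oh(z+q)\le h_-(z)+CT^{-2a}\langle z\rangle+G(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Given $\theta$, choose $q_1,\dots,q_k\in Q_T$ one after another so that
\[
\dist\big(\theta+A\pi(q_1+z_1+\dots+z_{i-1}+q_i),\,\theta_{z_i}\big)\le T^{-a}.
\]
Let $q_{k+1}=\hat q_T-q_1-\dots-q_k$. Each of $q_1,\dots,q_{k+1}$ has the form $(s,y)$ with $T^b\le s\le(3n+1)T^b$ and $|y|\le nT^r$. Hence $h_+(q_i)\le G(T)$. Now apply \eqref{eq:sub} to $q_1,z_1,\dots,q_k,z_k,q_{k+1}$, and use Lemma \ref{lem:phase} for each $z_i$.

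(ii) Starting from the phase $0$, make the same choices for $j$ copies of $z$, and omit the last connector. We get
\[
\frac1j\,h(0;jz+q_1+\dots+q_j)\le h_-(z)+CT^{-2a}\langle z\rangle+G(T).
\]
Since $Q_T$ is compact and convex, $(q_1+\dots+q_j)/j$ tends to some $q\in Q_T$ along a subsequence. The claim follows from \eqref{eq:hom}.
\end{proof}

\begin{proposition}\label{prop:main}
For all $\theta\in\T^N$, $t>0$ and $y\in\R^d$,
\begin{equation}\label{eq:main}
-C\Phi(t)\le h(\theta;t,y)\le C\Phi(t)+\Gamma_1|y|^2/t .
\end{equation}
Moreover $G(T)\le C\Phi(T)$ for $T\ge T_0$.
\end{proposition}

\begin{proof}
Let $z=(t,y)$ with $t\ge T_0$ so large that $(3n+1)t^b\le t^{b'}\le t/2$. Then $\oh(z-\hat q_t)\le2\Gamma|y|^2/t$ and $\langle z-\hat q_t\rangle\le2\langle z\rangle$. Apply Lemma \ref{lem:cut} to $z-\hat q_t$, and then Lemma \ref{lem:glue}(i) with $T=t$. This gives
\[
h_+(z)\le(2\Gamma+Ct^{-2a})\frac{|y|^2}t+Ct^\chi+(n+1)E(t^{b'}).
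\]
For large $t$ the first coefficient is at most $\Gamma_1$. Bounded values of $t$ contribute at most a constant to $E$, so
\[
E(T)\le(n+1)E(T^{b'})+CT^\chi\qquad\text{for all }T\ge2.
\]
After $k\le\log\log T/\log(1/b')+C$ iterations the argument of $E$ is below $2$. Therefore $E(T)\le C(n+1)^kT^\chi\le C\Phi(T)$. This proves the upper bound in \eqref{eq:main} and the bound on $G$.

For the lower bound, \eqref{eq:basic} settles the case $t\le T_0$. It also gives $h\ge0$ unless $\langle z\rangle\le Ct$. In the remaining case, Lemma \ref{lem:glue}(ii) with $T=t$ and the inequality $\oh\ge0$ give $h_-(z)\ge-Ct^\chi-G(t)$.
\end{proof}

\subsection{Rate of convergence for the Cauchy problem}

\begin{proof}[Proof of Theorem \ref{thm:rate}(i), (ii) and Theorem \ref{thm:many}(i)]
We prove the bounds $C\Phi(t)$ and $C\ep\Phi(t/\ep)$. Theorem \ref{thm:rate} is then the case $\chi=0$. For Theorem \ref{thm:many}(i), take $\chi<1-\mu$ satisfying \eqref{eq:chi}.

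The bound on $m$ is \eqref{eq:main} with $y=0$. For the Cauchy problem, put $T=t/\ep$ and write
\[
u^\ep(x,t)=\inf_{x'}\{g(x')+m^\ep(x')\},\qquad m^\ep(x')=\ep\,m\Big(\theta+\frac{Ax'}\ep;T,\frac{x-x'}\ep\Big).
\]
Along the characteristic we have $u(x_0+sv,s)=g(x_0)+s\oL(v)$ for all $s\le t_1$. So the choice $x'=x_0$ gives $u^\ep(x,t)\le u(x,t)+C\ep\Phi(T)$.

Since $g$ is Lipschitz, the infimum may be restricted to $|x-x'|\le Ct$. For such $x'$, apply Lemma \ref{lem:glue}(ii) to $z=(t,x-x'-tv)/\ep$, which has $\langle z\rangle\le CT$. We obtain $(s,y)\in\ep Q_T$ with
\[
m^\ep(x')\ge(t+s)\oL\Big(\frac{x+sv+y-x'}{t+s}\Big)-s\oL(v)-p\cdot y-C\ep\Phi(T).
\]
By the Hopf--Lax formula,
\begin{equation}\label{eq:low}
g(x')+m^\ep(x')\ge u(x+sv+y,t+s)-s\oL(v)-p\cdot y-C\ep\Phi(T).
\end{equation}
As $s\le3\ep T^b$, we have $t+2s\le t_1$ for small $\ep$. Dynamic programming and $(\mathcal G_1)$ then give
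\begin{align*}
u(x,t)+2s\oL(v)=u(x+2sv,t+2s)&\le u(x+sv+y,t+s)+s\oL(v-y/s)\\
&\le u(x+sv+y,t+s)+s\oL(v)-p\cdot y+\Gamma|y|^2/s.
\end{align*}
Here $|y|^2/s\le\ep T^\chi$. So the right side of \eqref{eq:low} is at least $u(x,t)-C\ep\Phi(T)$.
\end{proof}

\subsection{The discounted problem and the growth rate of correctors}
From here to the end of Section \ref{sec:plane}, we assume $\sigma<1+1/d$ and take $\chi=0$, so that $a=1/2$.

\begin{lemma}\label{lem:disc}
For $0<\delta\le1$ we have $\|W_\delta\|_\infty\le C\Phi(1/\delta)$ and $\mathrm{Lip}_{\T^N}(W_\delta)\le C\big(\Phi(1/\delta)/\delta\big)^{1/2}$.
\end{lemma}

\begin{proof}
For a curve $\gamma$ on $(-\infty,0]$ with $\gamma(0)=0$, let $S_\gamma(t)$ be the cost of $\gamma|_{[-t,0]}$ in the phase $\theta$. By the optimal control formula and Fubini's theorem,
\[
W_\delta(\theta)=\inf_\gamma\int_{-\infty}^0e^{\delta s}\bL_p(\theta+A\gamma,\dot\gamma)\,ds=\inf_\gamma\int_0^\infty\delta e^{-\delta t}S_\gamma(t)\,dt.
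\]
By \eqref{eq:main}, every $\gamma$ has $S_\gamma(t)\ge-C(1+\delta t)\Phi(1/\delta)$. Next let $\gamma$ be a concatenation of curves of type $(1/\delta,0)$, each of cost at most $C\Phi(1/\delta)$. Any part of one of these has cost at least $-C\Phi(1/\delta)$, so $S_\gamma(t)\le C(1+\delta t)\Phi(1/\delta)$. This proves the first bound.

The infimum may be restricted to curves with $\int e^{\delta s}(1+|\dot\gamma|^2)\,ds\le C/\delta$. So $W_\delta-C\delta^{-1}|\theta|^2$ is concave, by $(\mathcal A_2)$. A supergradient $k$ of $W_\delta$ then satisfies $-2\|W_\delta\|_\infty\le k\cdot\zeta+C\delta^{-1}|\zeta|^2$ for all $\zeta\in\R^N$. Minimizing in $\zeta$ gives $|k|^2\le C\|W_\delta\|_\infty/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}(iii)]
As in \cite{CS}, we average the discounted solutions over the environment. Let $w(x)=W_\delta(\theta+Ax)$. By \eqref{eq:disc}, the increase of $w$ along a curve of duration $t$ is at most the cost of the curve plus $t\delta\|W_\delta\|_\infty$. Let $j\ge1$, $t=4^j\le\delta^{-1/2}$ and $|x|\le2^j$. Then \eqref{eq:main} and Lemma \ref{lem:disc} give
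\[
w(tv)-Cj^\beta\le w(x)\le w(-tv)+Cj^\beta .
\]
So the oscillation $O^\delta_j(\theta)$ of $w$ on $\{|x|\le2^j\}$ is at most $W_\delta(\theta-tAv)-W_\delta(\theta+tAv)+Cj^\beta$. Integrating in $\theta$ gives $\int O_j^\delta\,d\theta\le Cj^\beta$. Hence the nonnegative functions
\[
\sum_{j\ge1,\ 4^j\le\delta^{-1/2}}j^{-\beta-2}\,O^\delta_j(\theta)
\]
are bounded in $L^1(\T^N)$. By Fatou's lemma, for almost every $\theta$ they stay bounded along some sequence $\delta\to0$. The functions $w-w(0)$ are equi-Lipschitz by coercivity, and $\delta\|W_\delta\|_\infty\to0$. A locally uniform limit along a subsequence therefore solves \eqref{CP}, and its oscillation on $\{|x|\le2^j\}$ is at most $C_\theta j^{\beta+2}$ for every $j$.
\end{proof}

\section{Quasi-periodic correctors in the plane}\label{sec:plane}

We work under the assumptions of Theorem \ref{thm:plane}. Fix $\kappa\in(0,1/20)$ with
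\begin{equation}\label{eq:kappa}
\sigma(1+18\kappa)<\tfrac32-15\kappa .
\end{equation}
For large $T$, put $\ell=T^{1-6\kappa}$ and $B=C_0(\log T)^\beta$. By Proposition \ref{prop:main} and Lemma \ref{lem:disc}, we can choose $C_0$ so that $\|W_\delta\|_\infty\le B$ for $\frac1{2T}\le\delta\le\frac1T$, and
\begin{equation}\label{eq:B}
h_-(t,y)\ge-B\quad\text{for }t\le T,\qquad h_+(t,y)<B\quad\text{for }|y|^2\le t\le T.
\end{equation}
Constants do not depend on $T$.

\subsection{Approximate correctors and their characteristics}

\begin{definition}
A function $W\in\mathrm C(\T^N)$ is a \emph{$T$-corrector} if $\|W\|_\infty\le B$ and there is $\rho\in\mathrm C(\T^N)$ with $\|\rho\|_\infty\le B/T$ such that, for every $\theta$, the function $w(x)=W(\theta+Ax)$ is a viscosity solution of
\[
\bH(\theta+Ax,p+Dw)=\oH(p)+\rho(\theta+Ax).
\]
\end{definition}

For example, $W_\delta$ is a $T$-corrector when $\frac1{2T}\le\delta\le\frac1T$. By the optimal control formula, every curve satisfies
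\begin{equation}\label{eq:dom}
w(\gamma(s_2))-w(\gamma(s_1))\le\int_{s_1}^{s_2}\big(\bL_p(\theta+A\gamma,\dot\gamma)+\rho(\theta+A\gamma)\big)\,ds\qquad(s_1<s_2).
\end{equation}
Moreover every $x$ is the endpoint $\gamma(0)$ of a curve on $(-\infty,0]$ along which equality always holds. We call this curve a \emph{backward characteristic} of $W$.

\begin{lemma}\label{lem:escape}
A backward characteristic of a $T$-corrector satisfies $|\gamma(0)-\gamma(-t)|\ge ct-CB$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
The cost of $\gamma|_{[-t,0]}$ is at most $3B$. Choose $p_0$ with $2\tau:=\oH(p)-\oH(p_0)>0$. A bounded solution of the cell problem at $p_0$ with error $\tau$ shows that $\int_{-t}^0(\bL-p_0\cdot\dot\gamma+\oH(p_0)+\tau)\,ds\ge-C$. So the cost is at least $\tau t-|p-p_0|\,|\gamma(0)-\gamma(-t)|-C$.
\end{proof}

\subsection{Frames}
For a basis $\mathbf e=(e_1,e_2)$ of $\R^2$, let $P(\mathbf e,D)=\{s_1e_1+s_2e_2:|s_1|,|s_2|\le D\}$. For an integer $D\ge1$, an \emph{$(\mathbf e,D)$-frame} is a family of curves of the following form: for each $\omega\in(\Z e_1+\Z e_2)\cap P(\mathbf e,5D)$ and each $i\in\{1,2\}$, it has one curve from $\omega$ to $\omega+e_i$ contained in $\omega+P(\mathbf e,D)$.

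\begin{lemma}\label{lem:frame}
A curve that starts in $P(\mathbf e,D)$ cannot leave $P(\mathbf e,5D)$ before meeting a given $(\mathbf e,D)$-frame.
\end{lemma}

\begin{proof}
Use the coordinates $(s_1,s_2)$. Concatenate the curves of the frame along each of the four lines $s_i=\pm3D$. This gives lengthwise crossings of the four rectangles $\{2D\le\pm s_i\le4D,\ |s_{3-i}|\le4D\}$. Adjacent crossings meet in the corner squares. Their union therefore contains a closed curve that winds once around each point of $P(\mathbf e,D)$ and does not wind around points outside $P(\mathbf e,4D)$.
\end{proof}

We have no a priori bound of order $\sqrt\ell$ on the transversal deviation of minimizers of duration $\ell$. So we choose a basis adapted to the largest deviation that occurs.

\begin{lemma}\label{lem:basis}
There is an integer $D\ge2$ with the following property. For every large $T$ there is a basis $\x=(x_1,x_2)$ with $|x_i|\le C\ell$ such that:
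\begin{itemize}
\item[(i)] $\{sv+y:|s|\le\ell,\ |y|\le\sqrt\ell\}\subset P(\x,D)$;
\item[(ii)] in every phase and for $i=1,2$, there is a curve from $0$ to $x_i$ inside $P(\x,D)$, of duration at most $2\ell$ and cost at most $CB$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a curve, in any phase, \emph{cheap} if its duration is at most $\ell$ and its cost is at most $B$. By \eqref{eq:basic} its type $z$ satisfies $\langle z\rangle\le C\ell$, and hence $|\pi(z)|\le C\ell$. Let $\nu$ be a unit vector orthogonal to $v$, and let $Y$ be the supremum of $|\nu\cdot\pi(z)|$ over the types of cheap curves. By \eqref{eq:B}, $\sqrt\ell\le Y\le C\ell$.

Choose the type $z'$ of a cheap curve with $|\nu\cdot\pi(z')|\ge Y/2$. Put $z_1=(\ell,0)$, $z_2=z'+\hat q_\ell$ and $x_i=\pi(z_i)$. By \eqref{eq:B}, and by Lemma \ref{lem:glue}(i) at the scale $\ell$, we have $h_+(z_i)\le CB$ for $i=1,2$. Also $x_1=\ell v$, $|x_2|\le C\ell$ and $|\nu\cdot x_2|\ge Y/2$. Thus $\x$ is a basis, and the coordinates of a vector $x$ in this basis are bounded by
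\begin{equation}\label{eq:coord}
C\big(|x|/\ell+|\nu\cdot x|/Y\big).
\end{equation}
This proves (i).

For (ii), take a curve of type $z_i$ and cost at most $CB$. Its duration is at most $2\ell$. Cut it each time the cost since the last cut reaches $B$, or the time since the last cut reaches $\ell$. At most three pieces have cost below $B$, and by \eqref{eq:B} these have cost at least $-B$. So the number of pieces is bounded. Every initial part of a piece is cheap. Hence the curve stays in $\{|x|\le C\ell,\ |\nu\cdot x|\le CY\}$, and \eqref{eq:coord} concludes.
\end{proof}

\subsection{A rigidity estimate}

\begin{proposition}\label{prop:rigid}
For all large $T$ the following holds. Let $W$ and $W'$ be $T$-correctors, let $F=W'-W$, and let $\varpi_F$ be the modulus of continuity of $F$ on $\T^N$. Then
\[
\osc_{\T^N}F\le6\Delta,\qquad\text{where }\Delta=T^{-\kappa}+\varpi_F\big(T^{-1/2-2\kappa}\big).
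\]
\end{proposition}

\begin{proof}
Let $M=\max F=F(\theta_*)$. We work in the phase $\theta_*$ and write $f(x)=F(\theta_*+Ax)$. Put $K=\lceil T^{2\kappa}\rceil$ and $\eta=T^{-1/2-9\kappa}$. The plan is to build a frame on which $f$ is close to $M$, and then to carry this bound to every point along characteristics.

\medskip\noindent\underline{\textbf{Step 1. Monotonicity along characteristics.}}
Let $t\le CK^2\ell$. Then $t\le CT^{1-2\kappa}\le T$, and $2tB/T\le\Delta$ for large $T$. Subtracting \eqref{eq:dom} for $W$ and for $W'$, we get
\begin{align}
f(\gamma(-t))&\ge f(\gamma(0))-\Delta&&\text{along backward characteristics of }W,\label{eq:mono1}\\
f(\gamma(-t))&\le f(\gamma(0))+\Delta&&\text{along backward characteristics of }W'.\label{eq:mono2}
\end{align}

\noindent\underline{\textbf{Step 2. A grid of approximate periods.}}
By \eqref{eq:kappa}, condition $(\mathcal G_2)$ applies to the triple $(\frac12+9\kappa,\,1-9\kappa,\,\frac12-6\kappa)$. The corresponding box is the one in Lemma \ref{lem:basis}(i), multiplied by $T^{-3\kappa}$. Therefore
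\begin{equation}\label{eq:dense}
A\,P(\x,DT^{-3\kappa})\text{ is $\eta$-dense in }\T^N .
\end{equation}
So there are $\lambda_i\in x_i/K+P(\x,DT^{-3\kappa})$ with $\dist(A\lambda_i,\Z^N)\le\eta$, for $i=1,2$. Since $KT^{-3\kappa}\to0$, the matrix of $(K\lambda_1,K\lambda_2)$ in the basis $\x$ tends to the identity as $T\to\infty$. Hence $\lambda_1,\lambda_2$ are independent, and the grid
\[
\mathcal Z=\{j_1\lambda_1+j_2\lambda_2:\ j_1,j_2\in\Z,\ |j_1|,|j_2|\le K\}
\]
lies in $P(\x,D)$. As $CK^3\eta\le T^{-1/2-2\kappa}$ for large $T$, we have
\begin{equation}\label{eq:per}
|f(x+j_1\lambda_1+j_2\lambda_2)-f(x)|\le\Delta\qquad\text{for all }x\in\R^2\text{ and all integers }|j_1|,|j_2|\le CK^3 .
\end{equation}
In particular $f\ge M-\Delta$ on $\mathcal Z$.

\medskip\noindent\underline{\textbf{Step 3. Connecting three grid points.}}
Lemma \ref{lem:basis}(ii), used in the phases $\theta_*+A\omega$, gives an $(\x,D)$-frame. It consists of a bounded number of curves, each of duration at most $2\ell$ and cost at most $CB$. Along such a curve, the function
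\[
s\longmapsto\int_0^s(\bL_p+\rho)-w(\gamma(s))
\]
is nondecreasing by \eqref{eq:dom}, and its total increase is at most $CB$. The same holds for $W'$. Subtracting, we see that $f$ has total variation at most $CB$ along the curve. Since $CBT^\kappa\le K$, we can divide the frame into at most $K$ arcs, on each of which $f$ oscillates by at most $\Delta$.

Follow a backward characteristic of $W$ from each point of $\mathcal Z$. The set $P(\x,5D)$ has diameter at most $C\ell$. By Lemmas \ref{lem:escape} and \ref{lem:frame}, the characteristic meets one of the arcs within time $C\ell$, before leaving $P(\x,5D)$. By \eqref{eq:mono1}, $f\ge M-2\Delta$ along it until then. Thus $f\ge M-3\Delta$ on that arc.

The grid has $(2K+1)^2$ points, so some arc is reached from more than $2K+1$ of them. A line contains at most $2K+1$ grid points. Hence this arc is reached from three non-collinear points $\zeta_0,\zeta_1,\zeta_2\in\mathcal Z$. We obtain continuous curves $\gamma_i$ from $\zeta_0$ to $\zeta_i$, for $i=1,2$, which lie in $P(\x,6D)$ and on which $f\ge M-3\Delta$.

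\medskip\noindent\underline{\textbf{Step 4. A frame on which $f$ is almost maximal.}}
Let $e_i=\zeta_i-\zeta_0$ and $\mathbf e=(e_1,e_2)$. In the basis $(\lambda_1,\lambda_2)$, the vectors $e_i$ have integer coordinates of size at most $2K$, and their determinant is a nonzero integer. In the same basis, the points of $P(\x,7D)$ have coordinates of size at most $CK$. By Cramer's rule, $P(\x,7D)\subset P(\mathbf e,D')$ for an integer $D'\le CK^2$.

It follows that the curves $\gamma_i+\omega$, with $\omega\in(\Z e_1+\Z e_2)\cap P(\mathbf e,5D')$, form an $(\mathbf e,D')$-frame translated by $\zeta_0$. Each such $\omega$ is an integer combination of $\lambda_1,\lambda_2$ with coefficients of size at most $CK^3$. By \eqref{eq:per}, $f\ge M-4\Delta$ on this frame.

Now let $x\in P(\x,D)\subset\zeta_0+P(\mathbf e,D')$, and follow a backward characteristic of $W'$ from $x$. The set $P(\mathbf e,5D')$ has diameter at most $CK^2\ell$. By Lemmas \ref{lem:escape} and \ref{lem:frame}, the characteristic meets the new frame within time $CK^2\ell$. Then \eqref{eq:mono2} gives $f(x)\ge M-5\Delta$. Finally, \eqref{eq:dense} gives $F\ge M-6\Delta$ on all of $\T^N$.
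\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}}

\begin{proof}
Let $\delta$ be small, $T=1/\delta$ and $\delta'\in[\delta/2,\delta]$. Both $W_\delta$ and $W_{\delta'}$ are $T$-correctors. By Lemma \ref{lem:disc}, their difference $F$ satisfies
\[
\varpi_F(T^{-1/2-2\kappa})\le C(TB)^{1/2}\,T^{-1/2-2\kappa}\le T^{-\kappa}.
\]
Proposition \ref{prop:rigid} gives $\osc(W_{\delta'}-W_\delta)\le12\delta^\kappa$. Summing over dyadic scales, we find that $W_\delta-W_\delta(0)$ converges uniformly to some $W\in\mathrm C(\T^N)$, with $\osc(W_\delta-W)\le C\delta^\kappa$. Since $\delta\|W_\delta\|_\infty\to0$, the stability of viscosity solutions shows that $W(\theta+Ax)$ solves \eqref{CP} for every $\theta$.

By Lemma \ref{lem:disc}, $|W(\theta)-W(\theta')|\le C\delta^\kappa+C\delta^{-1}\dist(\theta,\theta')$ for all $\delta\in(0,1]$. So $W$ is H\"older continuous with exponent $\kappa/(1+\kappa)$.

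If $W'\in\mathrm C(\T^N)$ is another solution, then $W$ and $W'$ are $T$-correctors with $\rho=0$ for all large $T$. Letting $T\to\infty$ in Proposition \ref{prop:rigid} shows that $W'-W$ is constant. The last assertion follows by comparing $u^\ep$ with the solution $p\cdot x-t\oH(p)+\ep W(\theta+Ax/\ep)$.
\end{proof}

\section{Examples and Discussions}\label{sec:ex}

\subsection{An analytic example in dimension three}
The example is a quasi-periodic version of Hedlund's disjoint tunnels \cite{He}, built from the potential used in \cite{LS,HTZ}. To stay in a tunnel for a long time, a curve must first adjust its phase in the other tunnels. This forces a recursion like that of the Tower of Hanoi.

\begin{proof}[Proof of Theorem \ref{thm:3d}]
\noindent\underline{\textbf{Step 1. Construction.}}
Write $\theta=(\theta_1,\theta_2,\theta_3)\in(\T^2)^3$. Let $\alpha=(1,\sqrt2)$ and $Ax=(x_1\alpha,x_2\alpha,x_3\alpha)$. Then $(\mathcal D_1)$ holds. Let $v_1,v_2,v_3$ be the standard basis of $\R^3$ and $v_0=2v_1$. Let $j(i)\in\{1,2,3\}$ be the coordinate direction of $v_i$, and let $c_i=(0,i/4)\in\T^2$. With $\mathbf U(s,s')=2-\cos2\pi s-\cos2\pi s'$, define for $0\le i\le3$
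\[
\mathbf V_i(\theta)=\sum_{j\ne j(i)}\mathbf U(\theta_j-c_i),\qquad\Sigma_i=\{\mathbf V_i=0\}.
\]
Any two of the tori $\Sigma_i$ prescribe different values for a common coordinate $\theta_j$, so they are disjoint. Hence
\[
\mathbf V=\prod_i\mathbf V_i,\qquad
\mathbf X=\frac{\sum_iv_i\prod_{l\ne i}\mathbf V_l}{\sum_i\prod_{l\ne i}\mathbf V_l},\qquad
\bL(\theta,\xi)=\tfrac12|\xi-\mathbf X(\theta)|^2+\mathbf V(\theta)
\]
are real analytic, and $(\mathcal A_1)$, $(\mathcal A_2)$ hold. With $\Sigma=\bigcup_i\Sigma_i$ we have $\mathbf V\ge c\dist(\cdot,\Sigma)^2$. Also $\mathbf X=v_i$ on $\Sigma_i$.

In a phase $\theta\in\Sigma_i$, the line $s\mapsto sv_i$ has zero action, so $\oL(v_i)=0$. Since $\oL\ge0$ is convex, it vanishes on the simplex with vertices $v_0,\dots,v_3$. Let $v$ lie in its interior. Then $D\oL(v)=0$ and $\oH(0)=0$. The coordinates of $\mathbf X$ add up to at least $1$, so by Jensen's inequality a closed curve of duration $t$ has action at least $t/6$. Thus $\min\oH=-\oL(0)\le-1/6$.

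\medskip\noindent\underline{\textbf{Step 2. Rides.}}
Let $\gamma$ join $0$ to $tv$ in time $t$, in a phase $\theta$. Let $\mathcal E$ be the larger of its action and a large constant $\mathcal E_0(v)$. Fix $r_0\in(0,1/10)$ such that the $r_0$-neighborhoods of the $\Sigma_i$ have disjoint closures.

Divide $[0,t]$ into unit intervals. Call one \emph{bad} if $\dist(\theta+A\gamma,\Sigma)\ge r_0$ somewhere in it. If the action on a unit interval is at most $1$, then $\gamma$ is uniformly $\frac12$-H\"older there. So each bad interval carries action at least $c(r_0)>0$. We also call the last, incomplete, interval bad. A \emph{ride} is a maximal run of intervals that are not bad. There are at most $C\mathcal E$ bad intervals and at most $C\mathcal E$ rides.

During a ride, $\theta+A\gamma$ stays near a single $\Sigma_i$, and we say that the ride has direction $j(i)$. The other two coordinates of $\gamma$ vary by less than $1$ during the ride. The length of $\gamma$ over any set of times $I$ is at most $C(|I|+\mathcal E)$. These facts imply:
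\begin{itemize}
\item[$(*)$] If the $j$-th coordinate of $\gamma$ changes by $R\ge\mathcal E^2$ over a time interval, then this interval meets a ride of direction $j$ and duration at least $R/\mathcal E^2$.
\end{itemize}
Indeed, otherwise $R\le C\mathcal E+C\mathcal E\cdot R/\mathcal E^2$, which is false when $\mathcal E_0$ is large.

\medskip\noindent\underline{\textbf{Step 3. The recursion.}}
Consider two rides of duration at least $\tau\ge\mathcal E^6$, near $\Sigma_i$ and $\Sigma_{i'}$, with different directions. Let $j$ be the third direction. Each ride contains a time at which the distance to its torus is at most $\eta=C(\mathcal E/\tau)^{1/2}$. The increment $R$ of the $j$-th coordinate between these two times satisfies
\[
R\alpha=c_{i'}-c_i+\mathcal O(\eta)\pmod{\Z^2}.
\]
So $R=l+\mathcal O(\eta)$ for an integer $l$ with $l\sqrt2=(i'-i)/4+\mathcal O(\eta)$ modulo $1$. As $\eta$ is small, $l\ne0$. Since $\sqrt2$ is badly approximable and $\dist(4l\sqrt2,\Z)\le C\eta$, we get $|R|\ge c/\eta\ge\sqrt\tau/\mathcal E\ge\mathcal E^2$. By $(*)$, a ride of direction $j$ and duration at least $\sqrt\tau/\mathcal E^3$ lies between the two given rides.

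We may assume $t\ge\mathcal E^{12}$, since otherwise the lower bound is clear. Put $\tau_k=t^{2^{-k}}\mathcal E^{-6}$, so that $\tau_{k+1}=\sqrt{\tau_k}/\mathcal E^3\le\tau_k$. The second and third coordinates of $v$ are positive. So by $(*)$ there are rides of directions $2$ and $3$ with duration at least $\tau_0$.

Suppose we have a chronological list of $2^k+1$ rides of duration at least $\tau_k$, in which neighbors have different directions. If $t^{2^{-k}}\ge\mathcal E^{12}$, we can insert a new ride between each pair of neighbors, which gives such a list for $k+1$. At the first $k$ with $t^{2^{-k}}<\mathcal E^{12}$ we find
\[
C\mathcal E\ge2^k>\frac{\log t}{12\log\mathcal E}.
\]
Hence $\mathcal E\ge c\log t/\log\log t$. For large $t$ this exceeds $\mathcal E_0$, so it is a lower bound for the action.

\medskip\noindent\underline{\textbf{Step 4. No bounded corrector.}}
Suppose that \eqref{CP} with $p=0$ has a bounded solution for one phase. It is Lipschitz by coercivity, so limits of its translates give a bounded solution for every phase. Choose $\theta$ such that $c_i\notin\theta_j+\R\alpha$ in $\T^2$ for all $i,j$.

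A backward characteristic $\gamma$ of this solution has finite action on $(-\infty,0]$. The estimate on bad intervals, used with arbitrarily small $r_0$, shows that $\dist(\theta+A\gamma(s),\Sigma_i)\to0$ as $s\to-\infty$, for some $i$. For $j\ne j(i)$, the path $\theta_j+\gamma_j(s)\alpha$ therefore tends to $c_i$ in $\T^2$. Its lift to $\R^2$ then converges, so the coordinate $\gamma_j(s)$ converges. This gives $c_i\in\theta_j+\R\alpha$, a contradiction.
\end{proof}

\begin{remark}\label{rem:exc}
An exceptional set is needed in Theorem \ref{thm:plane}. Take $d=2$, $Ax=(x_1\alpha,x_2)$, $\theta=(\theta_1,\theta_2)\in\T^2\times\T$, $\bH=\frac12|p|^2-\mathbf U(\theta_1)$ and $p=(0,1)$. Then $\oH(p)=\frac12>\min\oH$ and $\bL_p=\frac12|\xi-p|^2+\mathbf U(\theta_1)$. The argument of Step 4 shows that there is no bounded corrector.
\end{remark}

\subsection{Optimality of the exponent for many frequencies}

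\begin{proof}[Proof of Theorem \ref{thm:many}(ii)]
Let $\mathbf U(\theta)=\frac1{2N}\sum_{i=1}^N\sin^2\pi\theta_i$ and
\[
\bL(\theta,\xi)=|\xi|+\mathbf U(\theta)(1-|\xi|)_+^2+(|\xi|-1)_+^2 .
\]
Since $0\le\mathbf U\le\frac12$, this is a convex nondecreasing function of $|\xi|$, and $(\mathcal A_1)$, $(\mathcal A_2)$ hold. In the phase $0$, a curve can wait at the origin with zero action and then move at unit speed. Together with $\bL\ge|\xi|$, this gives $\oL(v)=|v|$ for $|v|\le1$.

Let $0<|v|<1/2$ and $\mathcal E=c_0t^{1-2d/(N-1)}$, with $t$ so large that $1\le\mathcal E\le t/10$. Suppose that $m(\theta;t,tv)<t|v|+\mathcal E$. Then some curve from $0$ to $tv$ has length at most $t|v|+\mathcal E\le3t/5$ and satisfies
\[
\int_0^t\mathbf U(\theta+A\gamma)(1-|\dot\gamma|)_+^2\,ds\le\mathcal E .
\]
Its speed is at most $3/4$ on a set of times of measure at least $t/5$. So it passes through a point $x$ with $\dist(\theta+Ax,0)\le\eta:=C(\mathcal E/t)^{1/2}$.

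This point lies in the ellipsoid $\{|x|+|x-tv|\le t|v|+\mathcal E\}$, which is covered by $Ct(t\mathcal E)^{(d-1)/2}$ unit cubes. The $\eta$-neighborhood of the image of a unit cube under $A$ has measure at most $C\eta^{N-d}$. Thus the set of such phases $\theta$ has measure at most
\[
Ct(t\mathcal E)^{\frac{d-1}2}(\mathcal E/t)^{\frac{N-d}2}=Ct^d(\mathcal E/t)^{\frac{N-1}2}=Cc_0^{\frac{N-1}2}.
\]
For small $c_0$ this is at most $1/2$.
\end{proof}

\subsection{Outlook and Discussion}
Our results are indexed by velocities, like the rotation vectors of Aubry--Mather theory. The momenta $D\oL(\mathcal G)$ carry the whole Monge--Amp\`ere measure of $\oH$, but they need not have full Lebesgue measure, because many momenta can lock onto one resonant direction. In Remark \ref{rem:exc}, two independent frequencies are orthogonal to the same direction. For almost every $A$ this does not happen.

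\begin{question}
Let $d=2$ and $N\le4$. For almost every $A$, does a quasi-periodic corrector exist for Lebesgue almost every $p$ with $\oH(p)>\min\oH$?
\end{question}

In the plane we have removed the logarithm only for affine data.

\begin{question}
Under the assumptions of Theorem \ref{thm:plane}, is $m(\theta;t,tv)-t\oL(v)$ bounded from above? The corrector $W$ shows that it is bounded from below.
\end{question}

\end{document}
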